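\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Cee}{\mathbb C}
\newcommand{\Ree}{\mathbb R}
\newcommand{\Zee}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fpo}{\mathfrak{po}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fvect}{\mathfrak{vect}}
\newcommand{\fsvect}{\mathfrak{svect}}
\newcommand{\fvle}{\mathfrak{vle}}
\newcommand{\fmb}{\mathfrak{mb}}
\newcommand{\fvas}{\mathfrak{vas}}
\newcommand{\fkas}{\mathfrak{kas}}
\newcommand{\fksle}{\mathfrak{ksle}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ev}{{\bar0}}
\newcommand{\od}{{\bar1}}
\newcommand{\tto}{\longrightarrow}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Vol}{Vol}
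\newcommand{\ssec}{\subsection*}

\newtheorem*{Theorem}{Theorem}
\newtheorem*{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Remarks}{Remarks}

\begin{document}

\title{What cannot be quantized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Poisson Lie algebra $\fpo(2n)$ can be quantized, and it is an old
question whether its completely integrable systems always survive
quantization. They do not. We exhibit four polynomials in involution on
$\Ree^8$ that no quantum corrections can make commute, for any star
product and whether the corrections are polynomial, analytic, smooth or
formal. For polynomial corrections, three degrees of freedom suffice.

We also prove the conjecture of Leites and Shchepochkina that the five
exceptional simple vectorial Lie superalgebras, unlike the Poisson
bracket and the antibracket, have no deformations, even or odd.
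\end{abstract}

\maketitle

\section{Introduction}

Leites and Shchepochkina \cite{LS}, following Dirac, treat quantization
as a deformation of a \emph{Lie} superalgebra. They describe the
deformations of the Poisson bracket and of the antibracket, and they
warn that the answers depend on the class of functions and that
parameters may be odd. We solve two problems that arise from this point
of view, heeding both warnings. The known facts we use are stated in
\S4 (Background). The ground field is $\Cee$.

\ssec{1.1. The two problems}
Let $\cF$ be one of the following algebras of functions in
$q=(q_1,\dots,q_n)$ and $p=(p_1,\dots,p_n)$: polynomials, analytic or
smooth functions near the origin, or formal power series. Set
$\{p_i,q_j\}=\delta_{ij}$. The commutator of a star product, see
sec.~A.1, deforms the Lie algebra $\fpo(2n)=(\cF,\{\cdot,\cdot\})$.

Dirac's purpose was to quantize equations of motion, and one would like
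to keep their conservation laws. An \emph{integrable system} is a set of
functions $F_1,\dots,F_n\in\cF$, independent at a generic point, with
$\{F_i,F_j\}=0$. We call it \emph{quantizable in the class $\cF$} if
there are a star product $*$ on $\cF$ and series
\begin{equation}\label{quant}
\hat F_i\in F_i+\hbar\,\cF[[\hbar]]\quad\text{such that}\quad
\hat F_i*\hat F_j=\hat F_j*\hat F_i\ \text{ for all }i,j.
\end{equation}
This is a weak requirement. The series need not converge, and the
corrections may be of any degree and depend on all the variables.

\medskip
(1) Is every integrable system quantizable?
\medskip

The Poisson bracket and the antibracket give rise to series of simple
Lie superalgebras of vector fields. Besides the series, there are five
exceptional algebras \cite{Sh,K,CK1}:
\begin{equation}\label{five}
\fvle(3|6),\quad \fmb(3|8),\quad \fkas(1|6),\quad \fvas(4|4),\quad
\fksle(5|10).
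\end{equation}
In Kac's notation, these are $E(3|6)$, $E(3|8)$, $E(1|6)$, $E(4|4)$,
$E(5|10)$.

\medskip
(2) Can any of the exceptional brackets be quantized, or deformed in any
way, if only with an odd parameter?

\ssec{1.2. What was known}
A \emph{fixed} rule of quantization can destroy integrability.
Hietarinta \cite{Hi} showed on examples how corrections of order
$\hbar^2$ restore it. Garay and van Straten \cite{GS} studied Problem (1)
in general. They identified the successive obstructions, called
\emph{anomalies}, and proved that these vanish under additional
hypotheses. We know of no earlier polynomial or analytic system for
which all possible corrections were shown to fail.

For deformations of the serial algebras, see \cite{LS,LS2}, and, for
smooth functions, Konstein and Tyutin \cite{KT}. Cheng and Kac \cite{CK2}
studied filtered deformations with even parameters. This leaves out odd
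parameters, and also cocycles of negative degree, such as the one that
quantizes $\fpo(2n)$. Rigidity of the algebras \eqref{five} is
conjectured in \cite{LS2}.

\ssec{1.3. Main results}
1) {\bf Not every integrable system is quantizable} (Theorem 2.1). For
every $n\ge4$, there is a polynomial system with integer coefficients
that is not quantizable in any of the above classes. For $n=3$, there is
one that is not quantizable in the class of polynomials.

2) {\bf The five exceptional algebras are rigid} (Theorem 3.1): the whole
superspace $H^2(\fg;\fg)$ vanishes, for polynomial and for formal
coefficients.

\begin{Remarks}
1) The Groenewold--van Hove theorem forbids lifting the whole of
$\fpo(2n)$ to its quantization. Our first result says that even a finite
dimensional commutative subalgebra may have no lift.

2) Our systems are built from the classical limit of the string equation
of type $(2,3)$, whose quantum version is the first Painlev\'e equation,
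see Douglas \cite{Do} and the exposition in \cite{Ta}. Equations
\eqref{e1}, \eqref{e2} below are a version of the Lenard recursion from
that theory. The work lies in excluding all other corrections. Some of
them are of \emph{lower} weight than the classical functions, so one
cannot reduce to homogeneous corrections.

3) The proof of the second result uses standard tools: invariance under a
semisimple subalgebra \cite{F} and prolongation, cf.\ \cite{CK2}. For
$\fksle(5|10)$, whose grading is not inner, Weyl's inequalities bound the
degree of a cocycle.
\end{Remarks}

\ssec{1.4. Related problems}
For $n=1$, condition \eqref{quant} is empty. We do not settle Problem (1)
for $n=2$, nor for $n=3$ with non-polynomial corrections. We do not treat
the exceptional algebras with Laurent coefficients.

\section{Integrable systems that cannot be quantized}

\ssec{2.1. The systems}
Set $P=q_2^2(q_1p_1-q_2p_2)$. For $n=3$, let
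\begin{equation}\label{sys3}
\begin{gathered}
T=q_1q_2,\qquad H=P^2+2q_1-2q_1q_2q_3,\\
K=P^3+3q_1P+3q_1q_2p_3 .
\end{gathered}
\end{equation}
For $n=4$, let
\begin{equation}\label{sys4}
\begin{gathered}
S=q_1q_2,\qquad T=q_4,\qquad H=P^2+2q_4(q_1-q_3),\\
K=P^3+3q_1q_4P+3q_1^2q_2^2q_4p_3 .
\end{gathered}
\end{equation}

\begin{Theorem}
Both \eqref{sys3} and \eqref{sys4} are integrable systems.

{\em 1)} System \eqref{sys3} is not quantizable in the class of
polynomials.

{\em 2)} System \eqref{sys4} is not quantizable in the class of formal
power series. Hence it is not quantizable in the class of polynomials, or
of analytic or smooth functions on any neighborhood of the origin.

{\em 3)} For $n>4$, the same holds for system \eqref{sys4} supplemented
by $q_5,\dots,q_n$.
\end{Theorem}

The second sentence of 2) follows from the first by taking Taylor
series. The rest of the proof occupies secs.~2.2--2.7.

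\ssec{2.2. A common form of the two systems}
Put $y=q_3$, $\eta=p_3$, and change the remaining coordinates $q_i$ as
follows:
\begin{equation}\label{subst}
\begin{array}{llll}
q_1=tv,& q_2=1/v,& \kappa=1&\text{for \eqref{sys3}};\\[2pt]
q_1=v,& q_2=s/v,\quad q_4=t,& \kappa=s^2&\text{for \eqref{sys4}}.
\end{array}
\end{equation}
The vector field $q_2^2(q_1\partial_{q_1}-q_2\partial_{q_2})$ with symbol
$P$ becomes $\kappa v^{-1}\partial_v$. We write
\[
f'=\kappa v^{-1}\partial_vf,\qquad\text{so that}\qquad vv'=\kappa .
\]
In both cases, we get $T=t$ and
\begin{equation}\label{HK}
H=P^2+2t(v-y),\qquad K=P^3+3tvP+3\kappa t\eta ;
\end{equation}
in the second case, also $S=s$. The functions $H$, $K$ commute with $s$,
$t$, and
\[
\{K,H\}=\bigl((3P^2+3tv)\cdot2t-3tP\cdot2P\bigr)v'-6\kappa t^2=0 .
\]
The function $H$ involves $P$ but not $\eta$, whereas $K$ involves
$\eta$. So the functions are independent, and the systems are integrable.

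We now enlarge the class of functions so that we can integrate in $v$.
Let
\[
R_0=\Cee[[y,\eta]]((s)),\qquad R=\Cee[[y,\eta]]((v))((s))[\ell],
\qquad \partial_v\ell=1/v .
\]
The map $f\mapsto f'$ is onto $R$. Its kernel is $R_0$, whose elements we
call \emph{constants}. Let $\cB=R[[t,\hbar]]$ with the Moyal product $*$
in the variables $y$, $\eta$ only. For $f,g\in\cB$, we have
$\{f,g\}=f_\eta g_y-f_yg_\eta$ and
\[
f*g=fg+\tfrac{\hbar}{2}\{f,g\}+\cdots,\qquad
\langle f,g\rangle:=\tfrac1\hbar(f*g-g*f)\equiv\{f,g\}\bmod\hbar^2 .
\]
Let $\widetilde\cA$ be the algebra of formal series in $\hbar\partial_v$,
$\hbar\partial_s$, $\hbar\partial_t$ with coefficients in $\cB$ written
on the left. The product is given by the Leibniz rule. It is well defined
because this rule preserves the total degree in $\hbar$ and the three
operators.

Suppose that 1) or 2) fails. By sec.~A.1, we may assume that the star
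product is the Moyal product in $q_3,p_3$ and the composition of operators
$p_i=\hbar\partial_{q_i}$ in the other variables. Substitution
\eqref{subst} gives a homomorphism of this algebra into $\widetilde\cA$.
Indeed, polynomials in $tv$, $1/v$ lie in $R[t]$, and formal series in
$v$, $s/v$, $y$, $\eta$ lie in $R$. Series in the operators converge
because the substitution preserves the total degree just mentioned. We
obtain commuting elements
\begin{equation}\label{hats}
\hat S,\ \hat T,\ \hat H,\ \hat K\in\widetilde\cA\quad
\text{congruent to } s,\ t,\ H,\ K \text{ modulo }\hbar .
\end{equation}
For system \eqref{sys3}, the variable $s$ is a dummy one and we put
$\hat S=s$. We will show that elements \eqref{hats} do not exist.

\ssec{2.3. A normal form}
Every commutator is divisible by $\hbar$. So, for $k\ge1$, the map
$\exp(\hbar^{k-1}\ad g)$ is an automorphism, and it sends $f$ to
$f+\hbar^k\{g,f\}$ modulo $\hbar^{k+1}$. A product of such automorphisms
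over $k=1,2,\dots$ converges.

\medskip
{\bf Step 1.} \emph{We may assume that $\hat S=s$ and $\hat T=t$.} Let
$\hat S\equiv s+\hbar^kf_1$ and $\hat T\equiv t+\hbar^kf_2$ modulo
$\hbar^{k+1}$, and let $p_s,p_t$ be the symbols of
$\hbar\partial_s,\hbar\partial_t$. Commutativity gives
$\partial f_1/\partial p_t=\partial f_2/\partial p_s$. Hence
$f_1=-\partial g/\partial p_s$ and $f_2=-\partial g/\partial p_t$ for some
$g$, and $\exp(\hbar^{k-1}\ad g)$ removes $f_1$ and $f_2$. Induction on
$k$ proves the claim.

The same argument, applied in $\cF[[\hbar]]$, reduces 3) to 2). We may
assume that $\hat q_j=q_j$ for $j\ge5$. Then the other four series do not
depend on these $p_j$, and we set $q_j=0$ for $j\ge5$.

Now $\hat H$ and $\hat K$ lie in the centralizer $\cA$ of $s$ and $t$. It
consists of the series $\sum b_j\hat P^j$, where $b_j\in\cB$ and
$\hat P=\hbar\kappa v^{-1}\partial_v$. We have $[\hat P,b]=\hbar b'$ for
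$b\in\cB$, and $\cA/\hbar\cA=R[[t,P]]$.

\medskip
{\bf Step 2.} \emph{We may assume that $\hat H=\hat P^2+W$ with
$W\in\cB$.} For $g\in R[[t,P]]$, we have $\{H,g\}\equiv2Pg'$ modulo $t$.
Since $g\mapsto g'$ is onto, successive approximation in $t$ gives
\[
R[[t,P]]=\{H,R[[t,P]]\}+R[[t]] .
\]
So automorphisms $\exp(\hbar^{k-1}\ad g)$ of $\cA$ remove $\hat P$ from
all corrections to $H$.

\medskip
{\bf Step 3.} We have $\hat H\equiv\hat P^2$ modulo $(t,\hbar)$. By
successive approximation in $t$ and $\hbar$, every element of $\cA$ has a
unique expansion $\sum_{j\ge0}(a_j\hat P+b_j)\hat H^j$ with
$a_j,b_j\in\cB$. Take this expansion for $\hat K$, and set
$A=\sum a_jz^j$ and $B=\sum b_jz^j$, where $z$ is a central variable. By
\eqref{HK}, modulo $\hbar$ we have
\begin{equation}\label{class}
W\equiv2t(v-y),\qquad A\equiv z+tv+2ty,\qquad B\equiv3\kappa t\eta .
\end{equation}
For $a,b\in\cB$, replacing $\hat P^2$ by $\hat H-W$, we find
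\begin{multline*}
\tfrac1\hbar[\hat H,a\hat P+b]=
\bigl(2b'+\hbar a''+\langle W,a\rangle\bigr)\hat P\\
+2a'\hat H-2a'*W-a*W'+\hbar b''+\langle W,b\rangle .
\end{multline*}
By uniqueness of the expansion, $[\hat H,\hat K]=0$ means that
\begin{gather}
2B'+\hbar A''+\langle W,A\rangle=0,\label{e1}\\
2zA'-2A'*W-A*W'+\hbar B''+\langle W,B\rangle=0.\label{e2}
\end{gather}
Set $\deg t=\deg\hbar=\deg z=1$, and let $W_k$, $A_k$, $B_k$ be the
components of degree $k$. They are polynomials in $t,\hbar,z$ over $R$,
and the $W_k$ do not depend on $z$. By \eqref{class}, the components of
degree $0$ vanish.

\ssec{2.4. Orders of poles}
For $f\in R$, write $f=O(v^m)$ if
\[
f\in v^m\,\Cee[[y,\eta,v]]((s))[\ell] ,
\]
and call $f$ \emph{moderate} if this holds for some $m\in\Zee$. We apply
both notions to polynomials in $t,\hbar,z$ coefficientwise. A nonzero
moderate $f\in R$ has a leading term $v^j\varphi$ with
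$\varphi\in R_0[\ell]$.

The derivatives $\partial_y$, $\partial_\eta$ preserve $O(v^m)$. If
$f=O(v^m)$, then $f'=O(v^{m-2})$. If $f'=O(v^m)$, then $f$ is a constant
plus $O(v^{m+2})$.

Set $\cL f=(vf)'+\kappa f_y$. If $f=v^j\varphi+O(v^{j+1})$, then
\begin{equation}\label{lead}
\cL f=\kappa v^{j-1}\bigl((j+1)\varphi+\varphi_\ell\bigr)+O(v^j).
\end{equation}
For $j\ne-1$, the map $\varphi\mapsto(j+1)\varphi+\varphi_\ell$ is
injective and preserves the degree in $\ell$.

\begin{Lemma}
If $f\in R$ and $\cL f=O(v^{-m})$ with $m\ge2$, then $f=O(v^{1-m})$.
\end{Lemma}

\begin{proof}
The operator $\kappa^{-1}\cL$ acts separately on the coefficient of each
power of $s$. Each of these coefficients lies in
$\Cee[[y,\eta]]((v))[\ell]$, so it is moderate. If its leading term has
exponent $j\le-2$, then $j-1\ge-m$ by \eqref{lead}. Otherwise
$j\ge-1\ge1-m$.
\end{proof}

\ssec{2.5. The terms of degree one}
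In degree $1$, equation \eqref{e1} says that $B_1'=0$. Hence
\[
B_1=3\kappa t\eta+\hbar\beta,\qquad\text{where }\beta\in R_0 .
\]
By \eqref{class}, $A_1=z+\alpha$ with $\alpha$ linear in $t,\hbar$. In
degree $2$, equation \eqref{e2} reads
\[
2z\alpha'-2\alpha'W_1-(z+\alpha)W_1'+\{W_1,B_1\}=0 .
\]
The coefficient of $z$ gives $2\alpha'=W_1'$. Put
$u=\frac13(W_1+\alpha)$ and $r=\frac13(W_1-2\alpha)$. Then
\[
W_1=2u+r,\qquad A_1=z+u-r,\qquad r'=0,\qquad u=tv+\hbar a
\]
for some $a\in R$. The terms without $z$ give
$6uu'=2\{u,B_1\}+\{r,B_1\}$. Taking the coefficients of $t\hbar$ and
$\hbar^2$, we get
\begin{equation}\label{a}
\cL a\in R_0,\qquad 3aa'-\{a,\beta\}\in R_0 .
\end{equation}
By Lemma 2.4 and \eqref{lead}, the first condition gives
$a=\varphi/v+O(1)$ with $\varphi\in R_0$. Then
$aa'=-\kappa\varphi^2v^{-4}+O(v^{-3})$. Since $R_0$ is a domain, the second
condition forces $\varphi=0$. Applying \eqref{lead} with $j=0$ and then
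with $j=1$, we find that $a=\gamma v+O(v^2)$ with $\gamma\in R_0$. Thus
\begin{equation}\label{u}
u=\tau v+O(v^2),\qquad\text{where }\tau=t+\gamma\hbar .
\end{equation}
In particular, $W_1,A_1,B_1=O(1)$ and $W_1',A_1'=O(v^{-1})$.

\ssec{2.6. The linearized equation}
For $f\in R[t,\hbar]$, set
\[
\cM f=3(uf)'-\{f,B_1\}=3t\,\cL f+\hbar\bigl(3(af)'-\{f,\beta\}\bigr).
\]
If $\cM f$ is moderate, then so is $f$: apply Lemma 2.4 to the
coefficients of $\hbar^0,\hbar^1,\dots$ in turn. If
$f=v^j\varphi+O(v^{j+1})$ with $\varphi\in R_0[\ell,t,\hbar]$, then
\eqref{u} gives
\begin{equation}\label{leadM}
\cM f=3\kappa\tau\,v^{j-1}\bigl((j+1)\varphi+\varphi_\ell\bigr)+O(v^j).
\end{equation}
The factor $\tau$ in this formula will produce the obstruction.

Let $k\ge2$ and $\zeta=z-r$. The terms of degree $k+1$ in \eqref{e2} that
contain $A_k$ or $W_k$ add up to
\[
\Lambda_k=2(\zeta-2u)A_k'-2u'A_k-(\zeta+u)W_k'-2u'W_k+\{W_k,B_1\}.
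\]

\begin{Lemma}
Let $\Lambda_k=G+O(v^{-m})$, where $m\ge2$ and $G$ does not depend on $z$.
Then
\[
A_k=\tfrac12W_k+O(v^{2-m}),\qquad \cM W_k=-G+O(v^{-m}).
\]
\end{Lemma}

\begin{proof}
Put $A_k=\frac12W_k+E$. Then
\[
\Lambda_k=-\cM W_k+2(\zeta-2u)E'-2u'E .
\]
Expand the polynomial $E$ as $\sum E_j\zeta^j$. This does not affect
orders of poles, because $r$ does not depend on $v$ or $\ell$. For
$j\ge0$, the coefficient of $\zeta^{j+1}$ gives
\[
2E_j'=4uE_{j+1}'+2u'E_{j+1}+O(v^{-m}).
\]
By descending induction, $E_j'=O(v^{-m})$ and $E_j=O(v^{2-m})$ for all
$j$. The coefficient of $\zeta^0$ now gives the second formula.
\end{proof}

\ssec{2.7. The anomaly}
We apply Lemma 2.6 twice.

\medskip
{\bf The case $k=2$.} In degree $2$, equation \eqref{e1} reads
$2B_2'=-\hbar u''+3\{u,r\}$. Since $\{u,r\}=O(v)$, we get
\[
B_2=O(v^{-1}),\qquad \hbar B_2''=-\tfrac12\hbar^2u'''+O(v^{-1}).
\]
Apart from $\Lambda_2$ and $\hbar B_2''$, the terms of degree $3$ in
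\eqref{e2} are multiples of
\[
\{W_1,B_2\},\qquad \hbar\{A_1',W_1\},\qquad \hbar\{A_1,W_1'\},
\]
all of which are $O(v^{-1})$. So Lemma 2.6 applies with $m=2$ and
$G=\frac12\hbar^2u'''$. By \eqref{u},
$u'''=3\kappa^3\tau v^{-5}+O(v^{-4})$, and therefore
\[
\cM W_2=-\tfrac32\kappa^3\hbar^2\tau\,v^{-5}+O(v^{-4}).
\]
Hence $W_2$ is moderate. By \eqref{leadM}, its leading term is
$v^{-4}\varphi$, where $-3\varphi+\varphi_\ell=-\frac12\kappa^2\hbar^2$.
Thus
\begin{equation}\label{W2}
W_2=\tfrac16\kappa^2\hbar^2v^{-4}+O(v^{-3}),\qquad
A_2=\tfrac12W_2+O(1).
\end{equation}

\medskip
{\bf The case $k=3$.} In degree $3$, equation \eqref{e1} reads
\[
2B_3'=-\hbar A_2''-\{W_1,A_2\}-\{W_2,A_1\}
=-\tfrac12\hbar W_2''+O(v^{-4}).
\]
Hence
\[
B_3=O(v^{-6}),\qquad \hbar B_3''=-\tfrac14\hbar^2W_2'''+O(v^{-6}).
\]
Apart from $\Lambda_3$ and $\hbar B_3''$, the terms of degree $4$ in
\eqref{e2} are as follows:
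\begin{itemize}
\item $-2A_2'W_2-A_2W_2'=-\frac32W_2W_2'+O(v^{-6})$, by \eqref{W2};
\item $\{W_2,B_2\}=O(v^{-5})$ and $\{W_1,B_3\}=O(v^{-6})$;
\item multiples of $\hbar\{A_i',W_j\}$ and $\hbar\{A_i,W_j'\}$ with
$i+j=3$, which are $O(v^{-6})$;
\item the higher Moyal terms of $A_1'*W_1$, $A_1*W_1'$ and
$\langle W_1,B_1\rangle$, which are $O(v^{-1})$.
\end{itemize}
So Lemma 2.6 applies with $m=6$ and
$G=\frac32W_2W_2'+\frac14\hbar^2W_2'''$. By \eqref{W2},
\begin{align*}
W_2W_2'&=-\tfrac19\kappa^5\hbar^4v^{-10}+O(v^{-9}),\\
W_2'''&=-32\kappa^5\hbar^2v^{-10}+O(v^{-9}).
\end{align*}
Therefore
\[
\cM W_3=\tfrac{49}{6}\kappa^5\hbar^4v^{-10}+O(v^{-9}).
\]
Hence $W_3$ is moderate. By \eqref{leadM}, its leading term is
$v^{-9}\varphi$, where $\varphi\in R_0[\ell,t,\hbar]$ satisfies
\[
3\kappa\,(t+\gamma\hbar)(-8\varphi+\varphi_\ell)
=\tfrac{49}{6}\kappa^5\hbar^4 .
\]
This is an identity of polynomials in $t$. At $t=-\gamma\hbar$, its left
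hand side vanishes and its right hand side does not. This contradiction
proves Theorem 2.1. \qed

\begin{Remark}
The anomaly disappears once $t$ is inverted. The operators
\[
\hat P^2+w-2ty,\qquad
\hat P^3+\tfrac34(w\hat P+\hat Pw)+3\kappa t\eta ,
\]
where $w$ does not depend on $y,\eta$, commute if
$\frac32ww'+\frac14\hbar^2w'''=6\kappa t^2$. This is the derivative of the
first Painlev\'e equation, and it has the formal solution
\[
w=2tv+\frac{\kappa^2\hbar^2}{6v^4}
-\frac{49\kappa^4\hbar^4}{144\,t\,v^9}+\cdots .
\]
We have shown that no choice of corrections removes the pole at $t=0$ of
the third term.
\end{Remark}

\section{The exceptional vectorial superalgebras are rigid}

\ssec{3.1. The statement}
For an algebra with polynomial coefficients, we allow all cochains. For
its completion, which has formal coefficients, we allow all continuous
cochains. A cochain $c$ is of \emph{degree} $m$ if
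$c(\fg_i,\fg_j)\subset\fg_{i+j+m}$ for the grading of sec.~A.2. The
homogeneous components of a cocycle are cocycles, and homogeneous
cochains are the same in both settings.

\begin{Theorem}
Let $\fg$ be one of the algebras \eqref{five}, with polynomial or formal
coefficients. Then $H^2(\fg;\fg)=0$. Hence every formal deformation of
$\fg$, with finitely many even and odd parameters, is trivial.
\end{Theorem}

The second statement follows from the first by the usual induction on the
order in the parameters. The first is proved in secs.~3.2--3.6.

\ssec{3.2. Cocycles of non-negative degree}
Set $\fg_-=\bigoplus_{i<0}\fg_i$.

\begin{Lemma}
Let $k_0=1$ for $\fkas(1|6)$ and $k_0=0$ otherwise. A $2$-cocycle $c$ of
degree $m\ge0$ that vanishes on $\fg_-\times\fg_{\le k_0}$ is a coboundary.
\end{Lemma}

\begin{proof}
Suppose that $c$ vanishes on $\fg_-\times\fg_{<k}$, where $k>k_0$, and let
$X\in\fg_k$. For $Y,Z\in\fg_-$, the identity $dc(X,Y,Z)=0$ says that
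$c(X,\cdot):\fg_-\tto\fg$ is a derivation. Its degree is $k+m>k_0$. By
sec.~A.2, it equals $[b(X),\cdot]$ for a unique $b(X)\in\fg_{k+m}$. Extend
$b$ by zero on the other components. Then $c-db$ vanishes on
$\fg_-\times\fg_{\le k}$. The sum of these $b$ over all $k$ is a cochain of
degree $m$. So we may assume that $c(\fg_-,\fg)=0$.

Now $dc=0$ says that $c$ is $\fg_-$-invariant. Suppose that
$c(\fg_i,\fg_j)\ne0$ with $i,j\ge0$ and $i+j$ minimal. Then
$c(\fg_i,\fg_j)$ commutes with $\fg_-$ and has non-negative degree, which
contradicts transitivity. Thus $c=0$.
\end{proof}

\ssec{3.3. Invariant cocycles}
Let $\fs\subset\fg_0$ be the semisimple Lie algebra listed in sec.~A.2.
Both $\fg$ and the space of $1$-cochains vanishing on $\fs$ are built from
finite dimensional $\fs$-modules by direct sums and products. By
Whitehead's lemmas, $H^1(\fs;\cdot)$ and $H^2(\fs;\cdot)$ vanish on them.

Let $c$ be a $2$-cocycle. Since $H^2(\fs;\fg)=0$, we may assume that
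$c(\fs,\fs)=0$. Then $X\mapsto c(X,\cdot)$ is a $1$-cocycle on $\fs$ with
values in the second of these modules. So we may further assume that
\begin{equation}\label{inv}
c(\fs,\fg)=0,\quad\text{and hence $c$ is $\fs$-invariant.}
\end{equation}

In the rest of this subsection, $\fg\ne\fksle(5|10)$. Then the grading is
given by $\ad h$ for some $h\in\fg_0$. By Cartan's formula, the component
$c_m$ of degree $m$ satisfies $mc_m=d(c_m(h,\cdot))$. The sum
$\sum_{m\ne0}\frac1mc_m(h,\cdot)$ is a cochain of the allowed type. So we
may assume that $c$ is of degree $0$.

Such a $c$ is even. For $\fvle$, $\fmb$ and $\fkas$, this holds because the
parity of $\fg_k$ is that of $k$. For $\fvas$, the central element
$\sqrt{-1}\in SL(4)$ acts on the even and odd parts of $\fg_k$ by
$(\sqrt{-1})^k$ and $-(\sqrt{-1})^k$, respectively, and it preserves $c$.

The map $D=c(h,\cdot)$ is an even derivation of degree $0$ commuting with
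$\fs$. \emph{We claim that $D$ is a multiple of $\ad h$.}

If $\fg\ne\fvas$, then $\fg_{-1}$ is an irreducible $\fs$-module. Hence
some $D-\lambda\ad h$ vanishes on $\fg_{-1}$, and so on $\fg_-$. By
transitivity, it vanishes on $\fg$.

If $\fg=\fvas$, choose $\lambda$ so that $D_0=D-\lambda\ad h$ kills the
constant vector fields. On the constant odd elements, $D_0$ is a scalar
$\mu$. An element of non-negative degree is determined by its brackets
with the constant vector fields. So, by induction on the degree, $D_0=0$
on $\fg_\ev$ and $D_0=\mu$ on $\fg_\od$. Since $[\fg_\od,\fg_\od]\ne0$, we
get $\mu=0$.

Thus $D=\lambda\ad h$. Subtract $db$, where $b(h)=\lambda h$ and $b$
vanishes on the graded $\fs$-invariant complement of $\Cee h$. We arrive at
an even $\fs$-invariant cocycle of degree $0$ such that
\begin{equation}\label{red}
c(\fs\oplus\Cee h,\ \fg)=0 .
\end{equation}
These properties persist if we subtract $db$, where $b$ is even,
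$\fs$-invariant, of degree $0$ and vanishes on $\fs\oplus\Cee h$.

\ssec{3.4. The cases of $\fvle(3|6)$, $\fmb(3|8)$ and $\fkas(1|6)$}
Here $\fg_0=\fs\oplus\Cee h$. By the table in sec.~A.2, the $\fs$-module
$\fg_{-2}$ occurs exactly once in $\fg_{-1}\otimes\fg_{-1}$. For $\fmb$,
the module $\fg_{-3}$ occurs exactly once in $\fg_{-1}\otimes\fg_{-2}$. So,
on each of these products, $c$ is a multiple of the bracket. Taking for
$b$ a suitable scalar on $\fg_{-2}$, and then on $\fg_{-3}$, we make $c$
vanish on $\fg_-\times\fg_-$. By \eqref{red} and Lemma 3.2, this settles
$\fvle$ and $\fmb$.

For $\fkas$, one more step is needed. As in Lemma 3.2, for $X\in\fg_1$
the restriction of $c(X,\cdot)$ to $\fg_-$ is a derivation of degree $1$.
It therefore equals $[b(X),\cdot]$ for a unique $b(X)\in\fk(1|6)_1$, and
the map $b$ is $\fs$-equivariant. The irreducible module
$\fk(1|6)_1/\fg_1$ does not occur in $\fg_1$, so $b(\fg_1)\subset\fg_1$.
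Hence $c-db$ vanishes on $\fg_-\times\fg_{\le1}$, and Lemma 3.2 applies.

\ssec{3.5. The case of $\fvas(4|4)$}
Here $\fg_-=\fg_{-1}=V^*\oplus V$ with $V$ odd, and the odd part of $\fg_0$
is $\Lambda^2V\oplus S^2V$. Since $\fg_{-2}=0$, we have
$c(\fg_-,\fg_-)=0$. By \eqref{red}, the restriction of $c$ to
$\fg_0\times\fg_{-1}$ consists of $\fsl(V)$-invariant maps
\begin{gather*}
\Lambda^2V\otimes V^*\tto V,\qquad \Lambda^2V\otimes V\tto V^*,\\
S^2V\otimes V^*\tto V,\qquad S^2V\otimes V\tto V^* .
\end{gather*}
The last one is zero. Each of the first three is unique up to a factor,
and the bracket is nonzero on each of these three products.

Let $b$ act by scalars $\lambda,\mu,\nu$ on $\Lambda^2V$, $S^2V$, $V$,
respectively, and by zero elsewhere. On the three products, $db$ is the
bracket multiplied by $\lambda-\nu$, $\lambda+\nu$ and $\mu-\nu$. These
three numbers can be prescribed arbitrarily. So we can make $c$ vanish on
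$\fg_-\times\fg_{\le0}$, and Lemma 3.2 applies.

\ssec{3.6. The case of $\fksle(5|10)$}
Here $\fg_0=\fs=\fsl(V)$, where $\dim V=5$, and $c$ satisfies \eqref{inv}.
By sec.~A.2, the components of $\fg$ are irreducible $GL(V)$-modules with
the following highest weights:
\[
\begin{array}{ll}
E_a=\fg_{2a-2}: & (a,0,0,0,-1),\quad a\ge0;\\[2pt]
O_a=\fg_{2a-3}: & (a,1,0,0,0),\quad a\ge1 .
\end{array}
\]
If $|\lambda|$ is the sum of the coordinates of the highest weight, then
the degree is $2|\lambda|$ for type $E$ and $2|\lambda|-5$ for type $O$.

A nonzero $\fs$-invariant map $M\otimes N\tto L$ between components
exists only if $L\otimes\det^j$ occurs in $M\otimes N$ for some $j\in\Zee$.
The highest weight $\nu$ of $L\otimes\det^j$ is
\[
(a+j,j,j,j,j-1)\ \text{ for }L=E_a,\qquad
(a+j,j+1,j,j,j)\ \text{ for }L=O_a .
\]
Let $\lambda$, $\mu$ be the highest weights of $M$, $N$. Weyl's
inequalities, see sec.~A.3, give
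\[
\begin{array}{ll}
E\otimes E:& 0=\lambda_4+\mu_4\le\nu_3\le\lambda_2+\mu_2=0;\\[2pt]
E\otimes O:& 0=\lambda_4+\mu_5\le\nu_4\le\lambda_2+\mu_3=0;\\[2pt]
O\otimes O:& 0=\lambda_5+\mu_5\le\nu_5\le\lambda_3+\mu_3=0 .
\end{array}
\]
So $j=1$ for maps $O\otimes O\tto E$, and $j=0$ in all other cases. Since
$|\nu|=|\lambda|+|\mu|$, the type of a map determines its degree:
\begin{equation}\label{degs}
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|}
\hline
 & E\otimes E & E\otimes O & O\otimes O\\
\hline
\text{values in }E & 0 & 5 & 0\\
\hline
\text{values in }O & -5 & 0 & 5\\
\hline
\end{array}
\end{equation}
Thus $c=c_{-5}+c_0+c_5$. Recall that $\fg_-=E_0\oplus O_1$, where
$E_0=V^*$ and $O_1=\Lambda^2V$. The product $O_1\otimes O_1$ is the sum of
three irreducible modules, with highest weights $(2,2,0,0,0)$,
$(2,1,1,0,0)$ and $(1,1,1,1,0)$.

\medskip
{\bf Degree $0$.} The $\fs$-module $E_0$ occurs once in $O_1\otimes O_1$.
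As in sec.~3.4, we make $c_0$ vanish on $\fg_-\times\fg_-$ and apply
Lemma 3.2.

\medskip
{\bf Degree $5$.} By \eqref{degs}, $c_5(E_0,E_0)=0$. The remaining
components on $\fg_-\times\fg_-$ are maps $E_0\otimes O_1\tto E_2$ and
$O_1\otimes O_1\tto O_3$. The highest weights in $E_0\otimes O_1$ are
$(1,1,0,0,-1)$ and $(1,0,0,0,0)$, so the first map is zero. The second is
zero by the above decomposition of $O_1\otimes O_1$. Lemma 3.2 applies.

\medskip
{\bf Degree $-5$.} By \eqref{degs}, $c_{-5}$ vanishes if either argument
is odd. For $X,Y\in\fg_\ev$ and $\omega\in\fg_\od$, the identity
$dc_{-5}(X,Y,\omega)=0$ therefore reduces to $[c_{-5}(X,Y),\omega]=0$. So
the $2$-form $c_{-5}(X,Y)$ has zero wedge product with every constant
$2$-form on $\Cee^5$. Hence $c_{-5}=0$.

This completes the proof of Theorem 3.1. \qed

\section{Appendix: Background}

\ssec{A.1. Star products}
A \emph{star product} on $\cF$ is an associative $\Cee[[\hbar]]$-bilinear
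product
\[
f*g=fg+\sum_{k\ge1}\hbar^kC_k(f,g)
\]
on $\cF[[\hbar]]$ such that $C_1(f,g)-C_1(g,f)=\{f,g\}$. Here the $C_k$ are
bidifferential operators with coefficients in $\cF$.

The obstructions to equivalence of two star products for a symplectic
structure lie in the second de Rham cohomology, see \cite{GR}. This
cohomology vanishes for polynomials and for formal series. So, in these
two classes, any two star products are isomorphic by a map that is the
identity modulo $\hbar$. Such a map preserves condition \eqref{quant}.

\ssec{A.2. The exceptional algebras}
The following facts are from \cite{Sh,K,CK1}. Each algebra \eqref{five}
has a $\Zee$-grading of finite depth with finite dimensional components.
The subalgebra $\fg_-$ is generated by $\fg_{-1}$. The grading is
\emph{transitive}: no nonzero element of non-negative degree commutes with
$\fg_-$. The semisimple Lie algebra $\fs\subset\fg_0$ and the negative
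components, as $\fs$-modules, are as follows:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|c|}
\hline
\fg & \fs & \fg_{-1} & \fg_{-2} & \fg_{-3}\\
\hline
\fvle(3|6) & \fsl(3)\oplus\fsl(2) & \Cee^3\otimes\Cee^2 &
 \Lambda^2\Cee^3 & 0\\
\fmb(3|8) & \fsl(3)\oplus\fsl(2) & \Cee^3\otimes\Cee^2 &
 \Lambda^2\Cee^3 & \Cee^2\\
\fkas(1|6) & \fo(6) & \Cee^6 & \Cee & 0\\
\fvas(4|4) & \fsl(4) & V^*\oplus V & 0 & 0\\
\fksle(5|10) & \fsl(5) & \Lambda^2V & V^* & 0\\
\hline
\end{array}
\]
Except for $\fvas$, the parity of $\fg_k$ is that of $k$. In the first
three cases, $\fg_0=\fs\oplus\Cee h$, where $\ad h$ acts on $\fg_k$ by $k$.

\emph{Prolongs.} Except for $\fkas$, the algebra $\fg$ is the generalized
Cartan prolong of $(\fg_-,\fg_0)$. This means that every derivation
$\fg_-\tto\fg$ of degree $k\ge1$, even or odd, is $[X,\cdot]$ for a unique
$X\in\fg_k$.

The contact superalgebra $\fk(1|6)$ has the same property. Its component
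$\fk(1|6)_1=\Cee^6\oplus\Lambda^3_+\oplus\Lambda^3_-$ is the sum of three
pairwise non-isomorphic irreducible $\fo(6)$-modules. The algebra
$\fkas\subset\fk(1|6)$ is the partial prolong with the same non-positive
part and with $\fg_1=\Cee^6\oplus\Lambda^3_+$. For it, the above property
holds for $k\ge2$.

\emph{The algebra $\fvas(4|4)$.} Here $\fg_\ev=\fvect(4|0)$ and
$\fg_\od=\Omega^1\otimes\Vol^{-1/2}$. The bracket of odd elements is
\[
[\omega_1,\omega_2]=d\omega_1\wedge\omega_2+\omega_1\wedge d\omega_2
\in\Omega^3\otimes\Vol^{-1}=\fg_\ev .
\]
The grading is given by the Euler field $h$, and $V=\Span(x_1,\dots,x_4)$.
As $\fs$-modules, the even and odd parts of $\fg_k$ are
$S^{k+1}V\otimes V^*$ and $S^{k+1}V\otimes V$.

\emph{The algebra $\fksle(5|10)$.} Here $\fg_\ev=\fsvect(5|0)$ is
identified with the space of closed $4$-forms, and $\fg_\od$ is the space
of closed $2$-forms. The bracket of odd elements is the wedge product. We
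have $V=\Span(x_1,\dots,x_5)$, and the grading is given by $\deg x_i=2$ and
$\deg(dx_i\wedge dx_j)=-1$. The $GL(V)$-modules of sec.~3.6 are the spaces
of homogeneous divergence-free fields and closed $2$-forms.

On even $1$-cochains, we use the convention
\[
db(X,Y)=[b(X),Y]+[X,b(Y)]-b([X,Y]) ;
\]
for odd ones, apply the Sign Rule.

\ssec{A.3. Weyl's inequalities}
Suppose that the irreducible $GL(n)$-module with highest weight $\nu$
occurs in the tensor product of those with highest weights $\lambda$ and
$\mu$. Then, see \cite{Fu},
\[
\nu_{i+j-1}\le\lambda_i+\mu_j\ \ (i+j\le n+1),\qquad
\nu_{i+j-n}\ge\lambda_i+\mu_j\ \ (i+j\ge n+1).
\]

\end{document}
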